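\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hT}{\widehat{\Theta}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rt}{\operatorname{root}}

\title{Coarse geometry of small cancellation groups and weakly embedded expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a group $\Gamma$ with a strong enough graphical small cancellation presentation, we construct Lipschitz projections onto the embedded relators which together recover the word metric up to a constant factor. It follows that $\Gamma$ has Property A, embeds coarsely into $\ell^p$, or embeds bi-Lipschitzly into $\ell^1$ if and only if its relators do so uniformly. It also follows that every expander mapped into $\Gamma$ concentrates near a single relator. We give two applications. First, there is a finitely generated group which contains a weakly embedded expander but no coarsely embedded expander. This answers a question of Arzhantseva and Tessera. Second, there is a finitely generated group without Property A which acts on a CAT(0) cube complex with quasi-isometrically embedded orbits. In particular, the exponent $1/2$ in the theorem of Guentner and Kaminker on Hilbert compression cannot be lowered for groups.
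\end{abstract}

\maketitle

\section{Introduction}
When a topological space is built by gluing, one expects to read its properties off the pieces that were glued. The same expectation is natural in coarse geometry, but it is harder to justify, since identifications made at different scales can interact. This paper justifies it for the gluing construction that is the main source of groups with bad large scale behaviour.

The first property to ask about is Yu's Property A. For spaces of bounded geometry it implies coarse embeddability into Hilbert space, and hence the coarse Baum--Connes conjecture \cite{Yu}. It has recently been shown to be equivalent to the equality of the maximal and reduced Roe algebras \cite{DT,FLZ}. Higginbotham and Weighill \cite{HW} attached a coarse quotient $X_G$ to an action of a group $G$ on a space $X$, and proved by averaging partitions of unity that Property A passes from $X$ to $X_G$ when $G$ is amenable. They also observed that every group is a coarse quotient of a coarsely trivial space. Without amenability, therefore, coarse quotients are at least as complicated as groups without Property A.

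Such groups were first constructed by Gromov \cite{Gromov}. One labels a sequence of finite graphs $R_k$ by a finite alphabet, and forms the group $\Gamma$ in which the labels of all closed paths are trivial. Osajda \cite{Osajda} found labellings which satisfy a graphical small cancellation condition, and for these the graphs $R_k$ embed isometrically into the Cayley graph of $\Gamma$. So any defect of the graphs is inherited by the group. We are concerned with the converse: can $\Gamma$ have defects which were not put into its relators? The difficulty is that an edge of the Cayley graph may lie in infinitely many copies of relators, and that these copies overlap along arbitrarily long paths.

We show that, as seen from a base point, the Cayley graph nevertheless splits into disjoint pieces, one for each copy of a relator and one for each leftover edge. We call these copies and edges blocks. To each block $\Theta$ we attach a projection $\pi_\Theta$ from $\Gamma$ to $\Theta$ with one small subtree collapsed, and we prove that
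$$
\frac19\, d(x,y)\ \leq\ \sum_\Theta d\big(\pi_\Theta(x),\pi_\Theta(y)\big)\ \leq\ 2\,d(x,y)
$$
for all $x,y\in\Gamma$ (Theorem \ref{main}). It follows that $\Gamma$ has Property A, embeds coarsely into $\ell^p$, or embeds bi-Lipschitzly into $\ell^1$ exactly when the relators do so uniformly (Corollary \ref{propA} and Theorem \ref{embedding}). Results of this kind are known for relatively hyperbolic groups, by work of Dadarlat and Guentner \cite{DG} and of Hume \cite{Hume}. For classical small cancellation groups, whose relators are cycles, Sledd \cite{Sledd} proved that the Assouad--Nagata dimension is at most two. For graphical presentations, the positive results of \cite{AO,Osajda} require walls in the relators together with a lacunarity condition. Neither is needed here.

Our first application concerns expanders. Gromov's original groups contain expanders only in a weak sense, namely through uniformly Lipschitz maps with small fibres, and this already prevents a coarse embedding into Hilbert space. Arzhantseva and Tessera asked in the introduction of \cite{AT} whether a weakly embedded expander always implies the presence of a coarsely embedded one. We show that it does not, even in a finitely generated group (Theorem \ref{weak}). We do not know of an earlier answer even for metric spaces. The statement excludes every expander from the whole group, so it cannot be proved by examining the relators alone.

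Our second application concerns how well a group without Property A can embed. Guentner and Kaminker \cite{GK} proved that a finitely generated group with Hilbert compression greater than $1/2$ has Property A. Ostrovskii \cite{Ostrovskii}, building on \cite{AGS}, showed that the exponent is sharp for graphs. For groups, Arzhantseva and Osajda \cite{AO} proposed using homology covers as relators, and Osajda \cite{Osajda} obtained in this way groups without Property A whose wall metric is proper. We prove that for such a group the wall metric can be bi-Lipschitz equivalent to the word metric (Theorem \ref{walls}). The Hilbert compression of this group is exactly $1/2$.

Our examples have infinitely many relators, and we do not obtain finitely presented ones. The method also does not apply to Gromov's random labellings, which do not satisfy our small cancellation condition.

Section \ref{secblocks} constructs the projections, and Section \ref{sectransfer} derives the permanence results. The two applications occupy Sections \ref{secweak} and \ref{secwalls}.

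\section{Preliminaries}
\subsection{Expanders and Property A}
Graphs carry the path metric in which edges have length one, and interior points of edges are regarded as points when this is convenient. We write $|E|$ for the number of vertices of a graph $E$, and $\partial A$ for the set of edges with exactly one end in a set $A$ of vertices.

A sequence $(E_i)$ of finite graphs with $|E_i|\to\infty$ is an \textbf{expander} if there are $D,h>0$ such that all degrees are at most $D$ and $|\partial A|\geq h|A|$ whenever $|A|\leq |E_i|/2$. We use two standard facts about a graph $E$ with these constants.
\begin{itemize}
\item[(E1)] For every map $F:E\to\ell^1$, the average of $\|F(x)-F(y)\|$ over all pairs of vertices is at most $D/h$ times its maximum over adjacent pairs.
\item[(E2)] If $|A|\geq|E|/2$, then at most $(1+h/D)^{-t}|E|$ vertices lie at distance more than $t\in\mathbb N$ from $A$. If $|A|\geq\delta|E|$, then all but $\varepsilon|E|$ vertices lie within a distance of $A$ that depends only on $\delta,\varepsilon,h,D$.
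\end{itemize}

\begin{Definition}
Let $f_i:E_i\to X$ be maps from connected graphs to a metric space, all $L$-Lipschitz for some $L$. They form a \textbf{coarse embedding} of $(E_i)$ if there is a nondecreasing unbounded function $\alpha$ with $d(f_i(x),f_i(y))\geq\alpha(d(x,y))$ for all $i,x,y$. If the $E_i$ are finite and $X$ has bounded geometry, they form a \textbf{weak embedding} if $\sup_{x\in X}|f_i^{-1}(x)|/|E_i|\to0$.
\end{Definition}

A space $X$ of bounded geometry has \textbf{Property A} if for all $R,\varepsilon>0$ there are $S>0$ and probability measures $\xi_x$ supported in the balls $B(x,S)$ such that $\|\xi_x-\xi_y\|_1\leq\varepsilon$ whenever $d(x,y)\leq R$ (see \cite{HR}). For a connected graph it suffices to take $R=1$. A family has Property A \textbf{uniformly} if one $S=S(R,\varepsilon)$ serves all its members. The subspaces of a space with Property A have it uniformly.

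\subsection{Graphical small cancellation}
Let $(R_k)$ be a family of finite connected graphs, each containing a cycle, whose edges are oriented and labelled by a finite set. A path is \textbf{reduced} if it does not backtrack. We assume that reduced paths carry freely reduced words, and that no two of the $R_k$ are isomorphic as labelled graphs. Let $\Gamma$ be the group generated by the labels, subject to the relations read on closed paths in the \textbf{relators} $R_k$. Let $\cG$ be its Cayley graph.

A reduced path in $R_k$ is a \textbf{piece} if its label is also read on a path in some $R_l$ which is not its image under a label-preserving isomorphism $R_k\to R_l$.

\begin{Definition}
The family $(R_k)$ is \textbf{admissible} if there are integers $P_k\geq1$ such that every piece in $R_k$ has length at most $P_k$, and $\girth(R_k)\geq100P_k$.
\end{Definition}

Admissibility implies the condition $Gr'(1/6)$ of \cite{GS}. Admissible families are supplied by the following theorem, with $P_k=\lfloor\girth(R_k)/100\rfloor$.

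\begin{Theorem}[Theorem 1 in \cite{Osajda}]\label{label}
Let $(R_k)$ be finite connected graphs of uniformly bounded degree, with $\girth(R_k)\to\infty$ and with $\diam(R_k)/\girth(R_k)$ bounded. After passing to a subsequence, they have a labelling as above such that the label of a reduced path of length at least $\girth(R_k)/100$ in $R_k$ is read on no other path in any $R_l$.
\end{Theorem}

From now on $(R_k)$ is admissible. Every label-preserving map $R_k\to\cG$ is an isometric embedding whose image is convex, that is, contains every geodesic between two of its vertices \cite[Section 2]{GS}. We call such an image $\Theta$ a \textbf{copy} of $R_k$ and put $P_\Theta=P_k$. Two label-preserving maps into $\cG$ which agree at a vertex are equal. Hence a reduced path lying in two distinct copies $\Theta,\Theta'$ is a piece in both, and has length at most $\min(P_\Theta,P_{\Theta'})$.

Every closed path in $\cG$ bounds a \textbf{reduced diagram}, in the sense of \cite{Gruber} and \cite[Section 2]{GS}. This is a van Kampen diagram in which the boundary of each face maps to a simple closed path in a copy, and in which no interior edge originates from the relators. We need only that this condition passes to subdiagrams, and that it makes every interior arc a piece. A \textbf{spur} is an edge with an endpoint of degree one.

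\begin{Lemma}\label{shell}
Let $\cD$ be a reduced diagram with nontrivial boundary path $w$. Then either $w$ backtracks along a spur of $\cD$, or $\cD$ has a face whose boundary is a subpath $Q$ of $w$ followed by at most three pieces.
\end{Lemma}
\begin{proof}
If $\cD$ is a single face, take $Q=w$. Otherwise, by Greendlinger's lemma in the form of \cite[Theorem 9.4]{MW}, $\cD$ has at least two spurs or shells. Here a shell is a face bounded by a subpath of the boundary cycle and at most three interior arcs. The starting point of $w$ is interior to the outer path of at most one of the two, and we take the other.
\end{proof}

\section{Blocks and projections}\label{secblocks}
Fix any vertex $o$ of $\cG$. The \textbf{height} of a vertex is $|x|=d(o,x)$, and we extend the height affinely over the edges. The first lemma is of a familiar type (compare \cite{ACGH}), and we prove the form that we need.

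\begin{Lemma}\label{entry}
Let $\gamma,\gamma'$ be geodesics from $o$ to vertices $a,a'$.
\begin{itemize}
\item[(a)] If $\gamma$ and $\gamma'$ meet a copy $\Theta$ exactly in $a$ and $a'$ respectively, then $d(a,a')\leq P_\Theta$.
\item[(b)] Suppose that $a=a'$, that $\gamma,\gamma'$ have different last edges, and that $\sigma$ is the trivial path; or suppose that $|a|=|a'|$ and that $\sigma$ is an edge from $a$ to $a'$. Then some copy $\Theta$ contains $\sigma$ and the last $2P_\Theta+1$ edges of $\gamma$.
\end{itemize}
\end{Lemma}
\begin{proof}
In both cases we apply Lemma \ref{shell} to a path $w=\gamma\sigma\gamma'^{-1}$. Suppose that it gives a face $\Pi$ of perimeter $N$, and let $P$ be the constant of the copy containing $\partial\Pi$. Then $N\geq100P$ and $|Q|\geq N-3P$. Since $\gamma$ and $\gamma'$ are geodesics, each of them contributes at most $N/2$ edges to $Q$.

(a) Assume that $a\neq a'$. Among all paths $\sigma$ in $\Theta$ from $a$ to $a'$ and all reduced diagrams for $w$, choose a pair for which the diagram has the fewest edges. The path $w$ can backtrack only inside $\sigma$, and a spur there could be deleted. So Lemma \ref{shell} gives a face $\Pi$.

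If $Q$ contains an edge of $\sigma$, then $\partial\Pi$ does not map into $\Theta$. Otherwise we could delete that edge together with the interior of $\Pi$, and reroute $\sigma$ around $\Pi$. Hence $\sigma$ contributes at most $\min(P,P_\Theta)$ edges to $Q$. Since $N-3P>N/2+P$, the path $Q$ contains edges of both $\gamma$ and $\gamma'$. It therefore contains all of $\sigma$, and $|\sigma|\leq P_\Theta$.

(b) Here $w$ does not backtrack, so Lemma \ref{shell} gives a face $\Pi$. Each of $\gamma,\gamma'$ contributes at least $N/2-3P-1\geq2P+1$ edges to $Q$. Thus $Q$ contains $\sigma$ and a final segment of $\gamma$ of this length.
\end{proof}

\begin{Definition}
For a copy $\Theta$, choose a vertex $c_\Theta\in\Theta$ of least height. The \textbf{threshold} of $\Theta$ is $t_\Theta=|c_\Theta|+2P_\Theta$. Its \textbf{base} is the subgraph $B_\Theta=\{x\in\Theta\mid |x|\leq t_\Theta\}$, and its \textbf{core} is $\Theta\setminus B_\Theta$. An edge of $\cG$ is \textbf{free} if its interior lies in no core.
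\end{Definition}

\begin{Lemma}\label{cores}
\begin{itemize}
\item[(a)] The base $B_\Theta$ is a tree, all of whose points lie within $3P_\Theta$ of $c_\Theta$.
\item[(b)] The cores of distinct copies are disjoint.
\item[(c)] The ends of a free edge have different heights. The cores, together with the free edges with their lower ends removed, partition $\cG\setminus\{o\}$.
\end{itemize}
\end{Lemma}
\begin{proof}
Write $P=P_\Theta$. A geodesic from $o$ to a vertex $x\in\Theta$ first meets $\Theta$ at a vertex $a$ with $d(a,c_\Theta)\leq P$, by Lemma \ref{entry}(a). By convexity it then stays in $\Theta$.

If $x\in B_\Theta$, then $d(a,x)\leq2P$. So $x$ is joined to $c_\Theta$ within $B_\Theta$ by a path of length at most $3P$. Together with the bound on the girth, this proves (a).

If $x$ lies in the core, then $|x|-|a|\geq P+1$. So every geodesic from $o$ to $x$ has its last $P+1$ edges in $\Theta$. If two cores meet, they share a vertex, and this gives a common path that is longer than a piece. This proves (b).

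By Lemma \ref{entry}(b), an edge whose ends have equal height lies in a core. So does a vertex with two descending edges. If a vertex lies in a core, then by the previous paragraph the interiors of all its descending edges lie in that core. Conversely, if the interior of an edge lies in a core, then so does its upper end. Thus the upper ends of free edges are exactly the vertices other than $o$ which lie in no core, and each is the upper end of only one edge. This proves (c).
\end{proof}

\begin{Definition}
A \textbf{block} is a copy or a free edge. For a free edge $\Theta$ with lower end $c_\Theta$, we put $B_\Theta=\{c_\Theta\}$ and $t_\Theta=|c_\Theta|$, and again call $\Theta\setminus B_\Theta$ its core. A block \textbf{owns} the edges whose interiors lie in its core. We write $\hT$ for the graph obtained from $\Theta$ by collapsing $B_\Theta$ to a vertex $*$, and $[x]$ for the image of $x\in\Theta$ in $\hT$.
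\end{Definition}

Every edge has exactly one owner. An edge of height at most $t_\Theta$, and in particular an edge of $B_\Theta$, is owned by a block whose threshold is less than $t_\Theta$.

Next we retract each block onto its base. For a free edge, let $r_\Theta$ be the constant map. For a copy, write $P=P_\Theta$, and for $x\in\Theta$ let $s=d(x,B_\Theta)$. If $s\geq25P$, put $r_\Theta(x)=c_\Theta$. If $s\leq25P$, then $x$ lies in the ball of radius $28P$ about $c_\Theta$ in $\Theta$. This ball is a tree, so $x$ has a unique nearest point $b\in B_\Theta$. We let $r_\Theta(x)$ be the point of the segment $[b,c_\Theta]$ at distance $\frac{s}{25P}d(b,c_\Theta)$ from $b$. In all cases $r_\Theta$ is the identity on $B_\Theta$, it is $\frac3{25}$-Lipschitz on each edge owned by $\Theta$, and
\begin{equation}\label{move}
d(x,r_\Theta(x))\leq2\,d([x],*).
\end{equation}

Define a discontinuous map $r:\cG\to\cG$ by $r(o)=o$ and by $r=r_\Theta$ on the core of each block $\Theta$. The sequence $x,r(x),r^2(x),\dots$ visits cores with strictly decreasing thresholds, and then reaches $o$.

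\begin{Definition}
The \textbf{projection} $\pi_\Theta:\cG\to\hT$ is given by $\pi_\Theta(x)=[r^i(x)]$ if $r^i(x)$ lies in the core of $\Theta$ for some $i\geq0$, and by $\pi_\Theta(x)=*$ otherwise.
\end{Definition}

For each $x$, only finitely many $\pi_\Theta(x)$ differ from $*$. For every $x\in\Theta$, including the points of $B_\Theta$, we have
\begin{equation}\label{recursion}
\pi_\Theta(x)=[x],\qquad \pi_{\Theta'}(x)=\pi_{\Theta'}(r_\Theta(x))\quad\text{for }\Theta'\neq\Theta.
\end{equation}

\begin{Theorem}\label{main}
For vertices $x,y$ of $\cG$, write $d_\Theta=d(\pi_\Theta(x),\pi_\Theta(y))$. Then
$$
\sum_\Theta d_\Theta\leq2\,d(x,y)\qquad\text{and}\qquad \sum_{\Theta\,:\,d_\Theta\geq1/4}d_\Theta\geq\frac19\,d(x,y).
$$
\end{Theorem}
\begin{proof}
We claim that if $u,v$ lie at distance $\tau$ along a closed edge owned by $\Theta$, then
\begin{equation}\label{side}
\sum_{\Theta'\neq\Theta}d(\pi_{\Theta'}(u),\pi_{\Theta'}(v))\leq\frac3{22}\,\tau.
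\end{equation}
Including the term $\Theta'=\Theta$, the sum is then at most $\frac{25}{22}\tau$, which gives the first inequality. We prove (\ref{side}) by induction on $t_\Theta$. The edges of the tree $B_\Theta$ have owners with smaller thresholds. So by induction the sum over all blocks is bounded by $\frac{25}{22}$ times the distance on $B_\Theta$. By (\ref{recursion}), the left side of (\ref{side}) is at most $\frac{25}{22}\cdot\frac3{25}\tau$, as claimed.

For the second inequality, let $\gamma$ be a geodesic from $x$ to $y$, and let $\ell_\Theta$ be the number of its edges owned by $\Theta$. Let $\eta_\Theta$ be the sum of $d(\pi_\Theta(u),\pi_\Theta(v))$ over the other edges $uv$ of $\gamma$. By (\ref{side}),
$$
\sum_\Theta\ell_\Theta=d(x,y),\qquad\sum_\Theta\eta_\Theta\leq\frac3{22}\,d(x,y).
$$
Suppose that $\ell_\Theta\geq1$. Then $\gamma\cap\Theta$ is a segment $[a,a']$. Put $e=d([a],[a'])$. We claim that $e\geq\ell_\Theta/2$. This is clear for a free edge.

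For a copy, a geodesic from $[a]$ to $[a']$ lifts to a path $\beta$ in $\Theta$ from $a$ to $a'$ with $e$ edges in the core and at most $6P_\Theta$ edges in the base. If $e\geq6P_\Theta$, then $\ell_\Theta\leq d(a,a')\leq2e$. Otherwise $\beta$ and $[a,a']$ are both shorter than $12P_\Theta$, so their union is a tree. Then $\beta$ traverses every edge of $[a,a']$, and $\ell_\Theta\leq e$. This proves the claim.

It follows that $d_\Theta\geq\ell_\Theta/2-\eta_\Theta$. The blocks with $\eta_\Theta>\ell_\Theta/4$ own at most $\frac{12}{22}d(x,y)$ edges of $\gamma$. Every other block with $\ell_\Theta\geq1$ has $d_\Theta\geq\ell_\Theta/4\geq1/4$. These blocks contribute at least $\frac{10}{88}d(x,y)\geq\frac19d(x,y)$.
\end{proof}

\section{Property A and embeddings into $\ell^p$}\label{sectransfer}
The projections give slowly varying partitions of unity which are subordinate to bounded neighbourhoods of the blocks.

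\begin{Theorem}\label{partition}
For every $\rho>0$ there are finitely supported probability measures $\mu_x$, $x\in\Gamma$, on the set of blocks such that $\|\mu_x-\mu_y\|_1\leq4d(x,y)/\rho$, and such that $d(x,\Theta)\leq2\rho$ whenever $\mu_x(\Theta)>0$.
\end{Theorem}
\begin{proof}
Order the blocks linearly, so that blocks with larger thresholds come earlier. Put $s_\Theta(x)=d(\pi_\Theta(x),*)$, and let $S_\Theta(x)$ be the sum of $s_{\Theta'}(x)$ over the blocks $\Theta'$ earlier than $\Theta$. Define
$$
w_\Theta(x)=\min\{\rho,\,S_\Theta(x)+s_\Theta(x)\}-\min\{\rho,\,S_\Theta(x)\},\qquad w_o(x)=\rho-\sum_\Theta w_\Theta(x).
$$
These numbers are nonnegative and have sum $\rho$. Increasing one $s_\Theta$ by $\varepsilon$ increases $w_\Theta$ by at most $\varepsilon$, and increases no other entry. So it changes $w$ by at most $2\varepsilon$ in $\ell^1$. By Theorem \ref{main}, $\|w(x)-w(y)\|_1\leq4d(x,y)$.

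If $w_\Theta(x)>0$, then the sequence $r^i(x)$ reaches $\Theta$. By (\ref{move}) it does so after moving a distance at most $2S_\Theta(x)<2\rho$. In the same way, $w_o(x)>0$ implies $|x|<2\rho$. Add $w_o(x)$ to the weight of a fixed block containing $o$, and divide by $\rho$.
\end{proof}

The first consequence follows by the gluing argument of \cite{DG}.

\begin{Corollary}\label{propA}
The group $\Gamma$ has Property A if and only if the relators have Property A uniformly.
\end{Corollary}
\begin{proof}
The relators embed isometrically into $\Gamma$, which gives one direction. For the other, fix $\varepsilon>0$ and take $\rho=8/\varepsilon$. On each block $\Theta$, choose measures $\xi^\Theta$ with uniformly bounded supports which vary by at most $\varepsilon/2$ over distances up to $4\rho+2$. On a free edge a constant measure will do. Let $p_\Theta(x)$ be a vertex of $\Theta$ nearest to $x$, and put
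$$
\xi_x=\sum_\Theta\mu_x(\Theta)\,\xi^\Theta_{p_\Theta(x)}.
$$
These measures are supported within a uniformly bounded distance of $x$. If $x,y$ are adjacent and $\mu_y(\Theta)>0$, then $d(p_\Theta(x),p_\Theta(y))\leq4\rho+2$. Hence $\|\xi_x-\xi_y\|_1\leq\|\mu_x-\mu_y\|_1+\varepsilon/2\leq\varepsilon$.
\end{proof}

\begin{Corollary}\label{concentrate}
Let $E$ be a finite graph satisfying the conditions for an expander with constants $D,h$, and let $f:E\to\Gamma$ be $L$-Lipschitz. For every $\varepsilon>0$ there is a block $\Theta$ such that all but $\varepsilon|E|$ vertices of $E$ are mapped within distance $8LD/(h\varepsilon)$ of $\Theta$.
\end{Corollary}
\begin{proof}
Take $\rho=4LD/(h\varepsilon)$. By (E1) there is $y\in E$ such that the average of $\|\mu_{f(x)}-\mu_{f(y)}\|_1$ over $x\in E$ is at most $\varepsilon$. This norm is at least the $\mu_{f(y)}$-measure of the set of blocks at distance more than $2\rho$ from $f(x)$. Exchanging the two averages, we find a block which is that far from $f(x)$ for at most $\varepsilon|E|$ vertices $x$.
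\end{proof}

To build embeddings, we first check that collapsing the base does no harm.

\begin{Lemma}\label{collapse}
For every copy $\Theta$ there are a finite tree $T$, a $3$-Lipschitz map $\kappa:\hT\to\Theta$ and a $1$-Lipschitz map $\tau:\hT\to T$ such that
$$
\max\{d(\kappa(x),\kappa(y)),\,d(\tau(x),\tau(y))\}\geq\tfrac12\,d(x,y)\qquad(x,y\in\hT).
$$
\end{Lemma}
\begin{proof}
Write $P=P_\Theta$ and $s=d(x,B_\Theta)$ for $x\in\Theta$. If $s\geq3P$, put $\kappa(x)=x$. If $s\leq3P$, let $\kappa(x)$ be the point of $[c_\Theta,x]$ at distance $\frac s{3P}d(c_\Theta,x)$ from $c_\Theta$. Since $d(c_\Theta,x)\leq3P+s$, this map is $3$-Lipschitz and moves points by at most $3P$. It is constant on $B_\Theta$, so it descends to $\hT$.

The ball of radius $30P$ about $*$ in $\hT$ is a tree. Let $T$ be the ball of radius $15P$, and let $\tau$ be the identity on $T$. For $15P\leq s\leq30P$, let $\tau(x)$ be the point of $[*,x]$ at distance $30P-s$ from $*$. Put $\tau(x)=*$ elsewhere.

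If $d(x,y)\geq12P$, then $d(\kappa(x),\kappa(y))\geq d(x,y)-6P\geq d(x,y)/2$. Suppose that $d(x,y)<12P$. Then either $\kappa$ fixes both points, or both lie in $T$. In either case one of the two maps does not decrease their distance.
\end{proof}

\begin{Theorem}\label{embedding}
Let $1\leq p<\infty$. The group $\Gamma$ embeds coarsely into $\ell^p$ if and only if the family $(R_k)$ does. It embeds bi-Lipschitzly into $\ell^1$ if and only if the relators do so with uniformly bounded distortion.
\end{Theorem}
\begin{proof}
Only the ``if'' parts need proof. Let $F_k:R_k\to\ell^p$ be $1$-Lipschitz with lower bound $\alpha$, and extend these maps affinely over the edges. At distance $t\geq1$ the extension separates points by at least $\alpha(t-1)-1$.

For a copy $\Theta$ of $R_k$, let $f_\Theta$ be the $\ell^p$-sum of the following three maps on $\hT$. For a free edge, use only the third.
\begin{itemize}
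\item The map $F_k\circ\kappa$.
\item The map $x\mapsto(\text{length of }e\cap[*,\tau(x)])_e$, where $e$ runs over the edges of $T$. It is $1$-Lipschitz. If $d(\tau(x),\tau(y))=t\geq2$, it separates $x$ and $y$ by at least $(t-2)^{1/p}$.
\item The barycentric coordinates $x\mapsto(\max\{0,1-d(x,v)\})_v$, where $v$ runs over the vertices of $\hT$. This map is $2$-Lipschitz, and it separates points at distance at least $1/4$ by at least $1/8$.
\end{itemize}
Translate so that $f_\Theta(*)=0$. The maps $f_\Theta$ are $6$-Lipschitz. By Lemma \ref{collapse} there is a nondecreasing unbounded function $\alpha'\geq1/8$, independent of $\Theta$, such that
$$
\|f_\Theta(x)-f_\Theta(y)\|\geq\alpha'(d(x,y))\qquad\text{whenever }d(x,y)\geq1/4.
$$
If $p=1$ and $\alpha$ is linear, then we can arrange that $\alpha'(t)\geq ct$ for some $c>0$.

Now put $\Phi(x)=(f_\Theta(\pi_\Theta(x)))_\Theta$, with values in the $\ell^p$-sum over all blocks. By Theorem \ref{main}, $\Phi$ is $12$-Lipschitz. Suppose that $\|\Phi(x)-\Phi(y)\|\leq R$. Then at most $(8R)^p$ blocks have $d_\Theta\geq1/4$, and each of them has $\alpha'(d_\Theta)\leq R$. The second inequality of Theorem \ref{main} now bounds $d(x,y)$ in terms of $R$. In the linear case it gives $\|\Phi(x)-\Phi(y)\|\geq\frac c9d(x,y)$.
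\end{proof}

\section{Weakly and coarsely embedded expanders}\label{secweak}
Our relators will be expanders with some long paths attached. A coarsely embedded expander will be forced to cross most of these paths, and they will be too numerous for that to be compatible with expansion. We start with a standard calculation for random graphs.

\begin{Lemma}\label{random}
For every large $n$ there is a graph $G$ on a set $V$ of $n$ vertices with the following properties.
\begin{itemize}
\item[(a)] All degrees are $11$ or $12$, and $\girth(G)>\frac1{100}\log n$.
\item[(b)] There is a matching $M$ with $|M|\geq n/5$ such that, in the graph $Z=G\setminus M$, we have $|\partial A|\geq|A|$ whenever $|A|\leq n/2$. In particular $\diam(Z)=O(\log n)$.
\item[(c)] Every set of $1\leq s\leq n/1100$ vertices spans at most $s+22s/\log(n/s)$ edges.
\end{itemize}
\end{Lemma}
\begin{proof}
Consider a uniformly random $12$-regular graph. By a theorem of Bollob\'as \cite{Bollobas}, with probability tending to one it satisfies $|\partial A|\geq3|A|$ for $|A|\leq n/2$.

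In the configuration model, the probability that some $s\leq n/1100$ vertices span at least $s+u$ edges, where $1\leq u\leq5s$, is at most
$$
\binom ns\binom{72s^2}{s+u}(6n)^{-s-u}\leq100^s(33s/n)^u\leq100^s(s/n)^{u/2}.
$$
Larger values of $u$ cannot occur. If $u\geq22s/\log(n/s)$, the bound is at most $2^{-s}(s/n)^{1/4}$. Take the least such integer $u$ for each $s$, and sum over $s$. We find that (c) holds with probability tending to one. This remains true after conditioning on the graph being simple, since that event has probability bounded away from zero.

Fix a graph with both properties. By (c), its cycles of length at most $\frac1{100}\log n$ are pairwise vertex-disjoint. Indeed, two which met would give $s\leq\frac1{50}\log n$ vertices spanning at least $s+1$ edges. Delete one edge from each of these cycles to obtain $G$, and let $M$ be a maximal matching in $G$. Then $|M|\geq\frac{11n}{2\cdot23}\geq n/5$. Since $Z$ was obtained by deleting two matchings, it satisfies (b).
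\end{proof}

For $2\leq j\leq\log n$, choose pairwise disjoint sets $M_j\subseteq M$ with $|M_j|=\lfloor n/(5j^3)\rfloor$. Replace each edge of $M_j$ by a path of length $2j$, which we call a \textbf{$j$-bridge}. Denote the resulting graph by $R(n)$. It has at most $2n$ vertices, and for $t\geq2$ at most $n/t$ of them lie at distance at least $t$ from $V$. Its degrees are at most $12$, its girth exceeds $\frac1{100}\log n$, and its diameter is $O(\log n)$.

\begin{Lemma}\label{sparse}
For every $\varepsilon\in(0,1)$ there is $\delta>0$ such that the following holds for large $n$. From any subgraph $T$ of $R(n)$ with $|T|\leq\delta n$, one can delete at most $3\varepsilon|T|$ edges so that all remaining components have diameter at most $2/\varepsilon$.
\end{Lemma}
\begin{proof}
Let $T'$ be a component of $T$. A bridge contributes to $T'$ at most one more edge than interior vertices, and it does so only if it lies entirely in $T'$. Apply Lemma \ref{random}(c) to $T'\cap V$. For small $\delta$, it shows that $T'$ has at most $(1+\varepsilon)|T'|$ edges.

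If $T'$ contains a cycle, then $|T'|\geq1/\varepsilon$ for large $n$. So deleting at most $\varepsilon|T'|+1\leq2\varepsilon|T'|$ edges turns $T'$ into a tree. Now root each tree, and delete the edges whose depths lie in the least frequent residue class modulo $\lceil1/\varepsilon\rceil$.
\end{proof}

\begin{Theorem}\label{weak}
There is a finitely generated group $\Gamma$ into which an expander maps by injective $1$-Lipschitz maps, but into which no expander embeds coarsely.
\end{Theorem}
\begin{proof}
By Theorem \ref{label}, a subsequence of the graphs $R(n)$ has an admissible labelling. Let $\Gamma$ be the group that it defines. The graphs $Z\subseteq R(n)$ form an expander, and they map injectively into the Cayley graph.

Suppose that $f_i:E_i\to\Gamma$ is a coarse embedding of an expander, with constants $D,h,L$. Choose a nondecreasing function $\omega$ such that $d(x,y)\leq\omega(d(f_i(x),f_i(y)))$. We take $i$ large and drop it from the notation. All constants below are independent of $i$.

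\emph{Step 1: most of $E$ lies near one relator.} Apply Corollary \ref{concentrate} with $\varepsilon=h/(4D)\leq1/4$. We obtain a constant $\rho$, a block $\Theta$, and a set $E'\subseteq E$ with $|E\setminus E'|\leq h|E|/(4D)$ whose image lies within $\rho$ of $\Theta$. For $x\in E'$, let $p(x)$ be a vertex of $\Theta$ nearest to $f(x)$. The preimage under $p$ of a set of diameter $t$ has diameter at most $\omega(t+2\rho)$. So it has at most $N(t)$ elements, for a function $N$ independent of $i$.

In particular $|E|\leq2N(0)|\Theta|$. Hence $\Theta$ is a copy of some $R(n)$, where $n\to\infty$ as $i\to\infty$, and
\begin{equation}\label{upper}
|E|\leq4N(0)\,n.
\end{equation}
We identify $\Theta$ with $R(n)$.

\emph{Step 2: there is $\delta_1>0$ with $|E|\geq\delta_1n$.} For each edge $xy$ of $E$ with both ends in $E'$, join $p(x)$ to $p(y)$ by a geodesic in $\Theta$. It has length at most $L'=L+2\rho$. Let $T$ be the union of these geodesics and of $p(E')$. Then $|T|\leq C_1|E|$, where $C_1=1+DL'$. Each edge of $T$ lies on at most $C_2=DN(2L')$ of the geodesics.

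Choose $\varepsilon\in(0,1)$ with $3\varepsilon C_1C_2<h/4$, and let $\delta$ be given by Lemma \ref{sparse}. Suppose that $C_1|E|\leq\delta n$, and cut $T$ as in that lemma. Delete from $E$ the edges with an end outside $E'$, and the edges whose geodesics use a deleted edge of $T$. Fewer than $h|E|/2$ edges of $E$ are deleted. Every remaining component has at most $N(2/\varepsilon)$ vertices, which is less than $|E|/2$ for large $i$. But then expansion shows that at least $h|E|/2$ edges were deleted. This contradiction shows that we may take $\delta_1=\delta/C_1$.

\emph{Step 3: many bridges have both ends near the image.} Put $t_0=\max\{2,4N(0)/\delta_1\}$. At most $N(0)n/t_0\leq|E|/4$ points $x\in E'$ satisfy $d(p(x),V)\geq t_0$. The remaining points of $E'$ form a set $E''$ with $|E''|\geq|E|/2$. For $x\in E''$, let $v(x)$ be a point of $V$ nearest to $p(x)$. The set $A=v(E'')$ has at least $\delta_1n/(2N(2t_0))$ elements.

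Put $t_1=2(\rho+t_0)$, and fix an integer $j>t_1+2L$. None of the constants chosen so far depends on $j$. By (E2) applied to $Z$, there is $t_2=t_2(j)$ such that all but $n/(40j^3)$ points of $V$ lie within distance $t_2$ of $A$ in the graph $Z$. Call a $j$-bridge \textbf{good} if both of its ends have this property. For large $n$ there are at least $n/(10j^3)$ such bridges in all, and they are disjoint. So at least $3n/(40j^3)$ of them are good.

We now use the projection $\pi_\Theta$ for a base point $o$ in $\Theta$. For such a base point, $B_\Theta$ is the ball of radius $2P_\Theta$ about $o$ in $\Theta$. A shortest cycle of $\Theta$ contains two vertices at distance at least $49P_\Theta$. For large $i$, no $j$-bridge meets the balls about both. Taking one of these two vertices as $o$, we arrange that at least $n/(30j^3)$ good bridges are disjoint from $B_\Theta$.

The map $\phi=\pi_\Theta\circ f:E\to\hT$ is $2L$-Lipschitz, and
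\begin{equation}\label{near}
d(\phi(x),[v(x)])\leq t_1\qquad(x\in E'').
\end{equation}

\emph{Step 4: the expander crosses these bridges.} Let $b$ be a good bridge disjoint from $B_\Theta$, and let $m$ be its midpoint. We claim that $d(\phi(z),m)\leq2L$ for some $z\in E$.

Choose $x,y\in E''$ such that $v(x)$ and $v(y)$ are joined to the two ends of $b$ by paths in $Z$ of length at most $t_2$. Then $d(f(x),f(y))\leq t_1+2t_2+2j$. Hence there is a path $x=z_0,\dots,z_l=y$ in $E$ with $l\leq\omega(t_1+2t_2+2j)$.

Form a path in $\hT$ from one end of $b$ to the other, as follows. Follow the first path in $Z$ to $[v(x)]$. Continue by geodesics through $\phi(z_0),\dots,\phi(z_l)$ to $[v(y)]$, and then follow the second path in $Z$. The length of this path is bounded independently of $i$. The girth of $\hT$ is at least $\girth(\Theta)-4P_\Theta$, which tends to infinity. So for large $i$ the union of this path with $b$ is a tree, and the path must pass through $m$.

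The paths in $Z$ avoid $m$. By (\ref{near}) and the inequality $j>t_1$, so do the first and the last geodesic. Thus $m$ lies on one of the geodesics from $\phi(z_k)$ to $\phi(z_{k+1})$. This proves the claim.

\emph{Step 5: contradiction.} Consider the $2L$-Lipschitz function $u(z)=d(\phi(z),[V]\cup\{*\})$ on $E$. By (\ref{near}), $u\leq t_1$ on $E''$, which contains at least half of $E$. By (E2) and (\ref{upper}), there are $C,c>0$, independent of both $i$ and $j$, such that at most $Ce^{-cj}n$ vertices satisfy $u\geq j-2L$.

On the other hand, Step 4 produces one such vertex for each of $n/(30j^3)$ bridges. These vertices are distinct, because their images lie in the interiors of distinct bridges. Therefore
$$
\frac1{30j^3}\leq Ce^{-cj},
$$
which is false for large $j$.
\end{proof}

\begin{Remark}
The relators in this proof embed isometrically into $\Gamma$. So their coarse disjoint union is a bounded geometry space with the same two properties.
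\end{Remark}

\section{Walls and the word metric}\label{secwalls}
Theorem \ref{embedding}, applied to the graphs of \cite{Ostrovskii}, already gives a group without Property A which embeds bi-Lipschitzly into $\ell^1$. In this section we use the blocks directly, in order to make the embedding equivariant. The relators and the walls are those of \cite{AGS,AO,Osajda}. What is new is the linear lower bound.

Let $(G_k)$ be a sequence of graphs from Lemma \ref{random}, labelled according to Theorem \ref{label}. Put $g_k=\girth(G_k)$ and $P_k=\lfloor g_k/100\rfloor$, and choose $K$ with $\diam(G_k)\leq Kg_k$ for all $k$. Let $q:Y_k\to G_k$ be the \textbf{$\mathbb Z/2$-homology cover}, that is, the cover corresponding to the kernel of $\pi_1(G_k)\to H_1(G_k;\mathbb Z/2)$. Give $Y_k$ the pulled back labelling.

The label of a reduced path of length greater than $P_k$ in $Y_k$ determines $k$ and determines the projection of the path. Since the cover is normal, two paths with such a label differ by a deck transformation. So the family $(Y_k)$ is admissible, with the constants $P_k$. For the same reason, each copy $\Theta$ of $Y_k$ in the Cayley graph has a well-defined covering map $q_\Theta:\Theta\to G_k$.

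For vertices $u,u'\in Y_k$, let $C(u,u')$ be the set of edges of $G_k$ traversed an odd number of times by the projection of a path from $u$ to $u'$. This set does not depend on the path, and together with $u$ it determines $u'$. It is an edge-disjoint union of simple cycles and one simple path from $q(u)$ to $q(u')$, which may be trivial.

\begin{Lemma}[\cite{AGS,Ostrovskii}]\label{cover}
Write $C=C(u,u')$. Then $|C|\leq d(u,u')\leq(1+2K)|C|$. If $|C|<g_k$, then $C$ is a simple path, and it is the projection of every geodesic from $u$ to $u'$.
\end{Lemma}
\begin{proof}
The first inequality is clear. There are at most $|C|/g_k$ cycles in the decomposition of $C$. For each of them, walk from $q(u)$ to the cycle, go around it, and return the same way. Then follow the path. The lift of this walk joins $u$ to $u'$ and has length at most $(1+2K)|C|$. If $|C|<g_k$, then there are no cycles and $d(u,u')=|C|$. A geodesic then traverses each edge of $C$ once, and no other edge.
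\end{proof}

Let $\Gamma$ be the group defined by $(Y_k)$. Call two edges of $\cG$ equivalent if they lie in a common copy $\Theta$ and have the same image under $q_\Theta$. A \textbf{wall} is a class of the equivalence relation that this generates.

A wall meets each copy $\Theta$ in a union of fibres of $q_\Theta$. So closed paths in copies cross it an even number of times, and hence so do all closed paths in $\cG$. Each wall therefore divides $\Gamma$ into two parts. Let $d_W(x,y)$ be the number of walls separating $x$ from $y$. This pseudometric is left-invariant, and $d_W\leq d$.

\begin{Theorem}\label{walls}
The group $\Gamma$ does not have Property A, and
$$
\frac{d(x,y)}{2+4K}\leq d_W(x,y)\leq d(x,y)\qquad(x,y\in\Gamma).
$$
\end{Theorem}
\begin{proof}
By a theorem of Willett \cite{Willett}, finite graphs of bounded degree, with minimal degree at least three and girth tending to infinity, do not have Property A uniformly. The graphs $Y_k$ are of this kind, so $\Gamma$ does not have Property A.

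Fix a base point $o$. It remains to show that $d_W(o,x)\geq|x|/(2+4K)$. For a copy $\Theta$ of $Y_k$, the base $B_\Theta$ has diameter at most $6P_k<g_k$. So $q_\Theta$ maps it isomorphically onto a subtree $T_\Theta$ of $G_k$.

We define the \textbf{root} of an edge $e$ by induction on the threshold of its owner $\Theta$. A free edge is its own root. If $\Theta$ is a copy and $q_\Theta(e)$ is not in $T_\Theta$, put $\rt(e)=(\Theta,q_\Theta(e))$. If $q_\Theta(e)$ is in $T_\Theta$, let $\rt(e)$ be the root of the edge of $B_\Theta$ above $q_\Theta(e)$.

By construction, the root is constant on the fibres of every $q_\Theta$, and hence on walls. Let $\psi(x)$ be the set of roots that occur an odd number of times along a path from $o$ to $x$. This set does not depend on the path, and $|\psi(x)|\leq d_W(o,x)$. We prove that $|\psi(x)|\geq|x|/(2+4K)$ by induction on $|x|$.

Let $x$ lie in the core of the block $\Theta$. Let $a$ be the vertex of height $t_\Theta$ on a geodesic from $o$ to $x$, so that $a\in B_\Theta$. Edges of height at most $t_\Theta$ have roots that come from blocks with smaller thresholds. If $\Theta$ is a free edge, it follows that $|\psi(x)|=|\psi(a)|+1$, and we are done.

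Suppose that $\Theta$ is a copy, and write $C=C(a,x)$, $T=T_\Theta$ and $P=P_\Theta$. Each edge of $C\setminus T$ gives a new root, which lies in $\psi(x)$. Each edge of $C\cap T$ cancels at most one element of $\psi(a)$. Hence
\begin{equation}\label{gain}
|\psi(x)|\geq|\psi(a)|+|C\setminus T|-|C\cap T|.
\end{equation}

We claim that $|C\cap T|\leq|C|/4$. The tree $T$ has diameter at most $6P$. So a simple path or cycle in $G_k$ which leaves $T$ needs at least $94P$ edges to return to it.

If $|C|<94P$, then by Lemma \ref{cover} the set $C$ is the projection of the geodesic from $a$ to $x$. The first edge of this geodesic is not in $B_\Theta$, so the first edge of $C$ is not in $T$. Hence $C$ has no edge in $T$.

If $|C|\geq94P$, decompose $C$ into simple cycles and one simple path. Each maximal subpath lying in $T$ has length at most $6P$. With at most one exception, each is followed by at least $94P$ edges outside $T$. Thus
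$$
|C\cap T|\leq6P+\tfrac6{94}|C|\leq\tfrac{12}{94}|C|,
$$
which proves the claim.

By (\ref{gain}) and Lemma \ref{cover},
$$
|\psi(x)|\geq|\psi(a)|+\frac{|C|}2\geq|\psi(a)|+\frac{|x|-|a|}{2+4K}.
$$
This completes the induction.
\end{proof}

\begin{Corollary}
There is a finitely generated group without Property A which acts on a CAT(0) cube complex so that the orbit maps are quasi-isometric embeddings for the combinatorial metric. This group embeds bi-Lipschitzly into $\ell^1$, and its Hilbert compression is exactly $1/2$.
\end{Corollary}
\begin{proof}
A space with walls embeds equivariantly into a CAT(0) cube complex, in such a way that the wall metric becomes the combinatorial metric \cite{CN}. So the first statement follows from Theorem \ref{walls}.

Send $x\in\Gamma$ to the indicator function of the set of walls separating $x$ from the identity. The distance between the images of $x$ and $y$ is $d_W(x,y)$ in $\ell^1$, and $d_W(x,y)^{1/2}$ in $\ell^2$. This gives the bi-Lipschitz embedding, and shows that the Hilbert compression is at least $1/2$. By \cite{GK}, a larger value would imply Property A.
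\end{proof}

\end{document}
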